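\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}
\newtheorem*{main}{Main Theorem}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\title{Weights of infinitely ramified $p$-adic Galois representations over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
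\maketitle

\section{Introduction and sketch of proof of the main theorem}

A $p$-adic representation of the absolute Galois group of a number field can be
ramified at infinitely many primes, and once this is allowed very little
constrains it. Ramakrishna [R] found the first irreducible examples. Khare,
Larsen and Ramakrishna [KLR] then showed that a two-dimensional mod $p$
representation of $G_\Q$ with large image can be lifted to $\Z_p$ while one
dictates its restriction to finitely many decomposition groups, including the one
at $p$. The bare lifting problem over global fields has now been solved by Luo
[Lu]: every mod $p$ representation of a global field lifts to characteristic zero.
We ask how much of this freedom remains over the next simplest fields, the
function fields of curves over number fields and $p$-adic fields.

Finitely ramified representations of these fields are known to be rigid. Shimizu
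[Sh] proved that the generalised Hodge--Tate weights of a $p$-adic local system do
not vary from point to point. Liu and Zhu [LZ] proved the same for the de Rham
property, and Petrov [P] showed that a geometrically irreducible local system is
de Rham up to twist. A representation with infinitely many branch points defines
no local system on a Zariski open subset of the curve, so these theorems say
nothing about it. In the light of [KLR] one might expect infinite ramification to
destroy the rigidity. For the weights, it does not.

Let $X$ be a curve over a finite extension $k$ of $\Q_p$; curves are smooth,
projective and geometrically connected. A representation of $G_{k(X)}$ has a fibre
at each $x\in X(\bar k)$, taken along a tangent vector if $x$ is a branch point.
The \emph{weights} at $x$ are the eigenvalues of the Sen operator of this fibre
(Definition~\ref{weights}).

\begin{main}
Let $X$ be a curve over a finite extension $k$ of $\Q_p$, and let
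$\rho:G_{k(X)}\to GL_n(\Q_p)$ be any continuous representation. Then the weights of
$\rho$ at $x$, counted with multiplicity, are the same for all $x\in X(\bar k)$.
\end{main}

\noindent
Remarks: 1) There is no hypothesis on the ramification or on the image.
Coefficients in a finite extension of $\Q_p$ are covered by restriction of scalars.

\noindent
2) The theorem is not Shimizu's in disguise. In Section~3 we construct a
geometrically irreducible representation of $G_{\Q_p(t)}$ with infinitely many
branch points.

\medskip
Since it applies to all continuous representations, the theorem has the following
consequences.

\begin{itemize}
\item \emph{Lifting fails over curves over number fields, for every $p$ and every
split reductive group $\bG$ other than a torus} (Theorem~\ref{nolift}). There are a
curve $X$ over a number field $k$, a finite field $\F$ of characteristic $p$ and a
surjection $G_{k(X)}\to\bG(\F)$ with no lift to characteristic zero, whatever
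ramification one allows in the lift or in its ring of coefficients. For $GL_2$ and
$p\ge5$ one can take $k=\Q$ and $\F=\F_p$.
\item \emph{Infinite ramification requires two weights that differ by $1$}
(Corollary~\ref{finite}). In particular the $7$-adic Lie extension unramified at $7$
of [KLR, \S2.3] is not a member of any non-constant family over the projective
line with the same group (Corollary~\ref{isolated}).
\end{itemize}

The lifting problem over general fields goes back to Khare [Kh] and is discussed
in [KhL] and [DF]. Two-dimensional representations of any field lift modulo $p^2$,
by Khare's argument and a remark of Serre, and they lift to characteristic zero
over an extension of degree prime to $p$ [DF]. The counterexamples of Merkurjev and
Scavia [MS], Scavia [Sc] and De Clercq [DC] have higher dimension and concern lifts
modulo $p^2$. The obstruction found here is of another kind.

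\medskip\noindent
{\bf Sketch of proof of Main Theorem:}
By inducing to $\PP^1$ we reduce to comparing the points $t=0$ and $t=\infty$. The
branch points may accumulate at these, so we cannot work on discs around them. We
work on the interval of Gauss norms $|t|=r$ that joins them. The ring of functions
on this interval becomes perfectoid when we adjoin the $p$-power roots of $t$ and
of $1$. Sen's method then gives a polynomial $S(r)$ whose coefficients are functions
of $t$ and vary continuously with $r$.

When $\log r/\log p$ is irrational, these coefficients are Laurent series. We show
that their derivatives vanish, because the representation extends to the first
order thickening $B^+_{dR}/{\rm Fil}^2$. The idea of extracting a differential
equation for the weights from $B_{dR}^+$ is Shimizu's; we need it only over a single
valued field. Thus $S(r)$ is a continuous function from an interval to a totally
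disconnected space, and is constant.

For the application to lifting we arrange two rational points on $X$. At the first,
any lift has infinite inertia, and this forces two weights to differ by $1$. At the
second, any lift is given by characters of a number field. A second continuity
argument, along an $\ell$-adic interval on which the residual representation is
wildly ramified, shows that in the adjoint representation these characters have
finite order. So the weights there are all $0$, which the Main Theorem forbids.

\section{The main results}

\subsection{The toolbox}

In this subsection and the next, $k$ is a finite extension of $\Q_p$ and $V$ is a
continuous finite-dimensional $\Q_p$-representation of $G_{k(X)}$. We write $\eps$ for
the $p$-adic cyclotomic character. Two standard facts will be used throughout.

\smallskip\noindent
1) A $p$-adic representation of $G_k$ has a \emph{Sen polynomial} in $k[Z]$, the
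characteristic polynomial of its Sen operator [Se]. It is multiplicative in exact
sequences and unchanged by restriction to an open subgroup. We normalise it so
that twisting by $\eps$ adds $1$ to its roots.

\smallskip\noindent
2) Let $x\in X(k')$ with $k'/k$ finite, and let $t$ be a uniformiser at $x$. The
decomposition group at $x$ is $D_x=G_{k'((t))}=\widehat\Z(1)\rtimes G_{k'}$. The
conjugation action of $G_{k'}$ shows, as in Grothendieck's monodromy theorem, that an
open subgroup $I$ of $\widehat\Z(1)$ acts unipotently on $V$.

\begin{definition}\label{weights}
Let $S_x(V)\in\bar k[Z]$ be the Sen polynomial of the restriction of $V$ along a section
$G_{k'}\to D_x$. Its roots are the \emph{weights} of $V$ at $x$.
\end{definition}

This is independent of the choices. Indeed $I$ acts trivially on the
semisimplification of $V|_{D_x}$, and two sections agree modulo $I$ on an open subgroup
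of $G_{k'}$.

\begin{lemma}\label{cusp}
If inertia at $x$ has infinite image on $V$, then two of the weights at $x$ differ
by $1$.
\end{lemma}
\begin{proof}
The logarithm of the action of $I$ is a nonzero $G_{k'}$-map $V(1)\to V$. So $V(1)$ and
$V$ have a common Jordan--H\"older factor.
\end{proof}

We use Sen's descent in the following form.

\begin{fact}\label{descent}
Let $\Lambda$ be a commutative $\Q_p$-Banach algebra with an isometric automorphism
$\gamma$, and let $\Lambda_0$ be a closed subalgebra fixed pointwise by $\gamma$. Suppose
$\Lambda=\Lambda_0\oplus\Lambda_1$ with $\Lambda_1$ a $\gamma$-stable $\Lambda_0$-module on which
$\gamma-1$ is invertible. Let $C\ge1$ bound the norms of this inverse and of the two
projections.

{\rm (a)} For each $\delta>0$ there is $\delta'>0$, depending only on $C$ and $\delta$, with the
following property. If $U\in GL_d(\Lambda)$ and $|U-1|<\delta'$, then for some
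$P\in GL_d(\Lambda)$ the matrix $P^{-1}U\gamma(P)$ lies in $GL_d(\Lambda_0)$, within $\delta$ of $1$.

{\rm (b)} Let $U,U'\in GL_d(\Lambda_0)$ be at distance less than $1/C$ from $1$. If
$P\in M_d(\Lambda)$ and $U\gamma(P)=PU'$, then $P\in M_d(\Lambda_0)$.
\end{fact}
\begin{proof}
See [BC, \S3.2]. For (a), let $U_1$ be the component of $U$ in $M_d(\Lambda_1)$. Changing basis
by $1+(1-\gamma)^{-1}U_1$ shrinks $U_1$ by a fixed factor, and one iterates. For (b), the
component $P_1$ satisfies $(\gamma-1)P_1=U^{-1}P_1U'-P_1$. If $P_1\neq0$, the right side has norm
less than $|P_1|/C$, which is impossible.
\end{proof}

Assume for the rest of this subsection that $\mu_{2p}\subset k$. Put $k_\infty=k(\mu_{p^\infty})$ and
$\Gamma=\Gal(k_\infty/k)\simeq\Z_p$. Choose a generator $\gamma_0$ with $\eps(\gamma_0)$ a positive integer.
Put $\gamma_n=\gamma_0^{p^n}$, and let $k_n$ be its fixed field. For a $k$-Banach algebra $A$, Tate's
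normalised traces [T, \S3.1] show that Fact~\ref{descent} applies to
\[
\Lambda=A\widehat\otimes_k\widehat k_\infty,\qquad \Lambda_0=A\otimes_kk_n,\qquad\gamma=\gamma_n,
\]
with $C$ independent of $n$. So a finite free $\Lambda$-module with a continuous semilinear
action of $\Gamma$ has, for large $n$, a basis in which $\gamma_n$ acts by a matrix $Q$ over
$A\otimes k_n$ close to $1$. Its \emph{Sen polynomial} is the characteristic polynomial of
$\log Q/\log\eps(\gamma_n)$. By (b) this is independent of the basis and of $n$. It commutes
with base change in $A$, and for $A=k$ it is Sen's.

Now take $X=\PP^1$ with coordinate $t$. For $0<r\le1$ the field $k_\infty(t^{1/p^\infty})$ carries the
Gauss norm
\[
\Big|\sum a_\alpha t^\alpha\Big|_r=\max|a_\alpha|r^\alpha .
\]
Let $R$ be the subring of functions regular at $t=0$, and put $|f|_0=|f(0)|$. For $f\in R$
the function $r\mapsto|f|_r$ is continuous on $[0,1]$. If $J\subset[0,1]$ is a closed interval or
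a point, let $B_J$ be the separated completion of $R$ for $\sup_{r\in J}|\ |_r$. Define $A_J$ in
the same way with $k$ in place of $k_\infty$. An orthogonal basis of $k_n/k$ remains orthogonal
for every Gauss norm, so
\[
B_J=A_J\widehat\otimes_k\widehat k_\infty .
\]
We have $B_0=\widehat k_\infty$. For $r>0$ the ring $B_r$ is the completion of the field
$k_\infty(t^{1/p^\infty})$, and we write $C_r$ for its completed algebraic closure.

\begin{lemma}\label{perfectoid}
The ring $B_J$ is perfectoid, and its Berkovich spectrum is $\{|\ |_r:r\in J\}$. In
particular $f\in B_J$ is a unit if $|f|_r\ne0$ for all $r\in J$.
\end{lemma}
\begin{proof}
In the spectrum of $\widehat k_\infty\langle t^{1/p^\infty}\rangle$ consider the rational subsets defined by
finitely many conditions of the following two kinds. The first is that
$|a_\alpha t^\alpha|\le|g|$ for all $\alpha$, where $g=\sum a_\alpha t^\alpha$ is a finite sum with $a_0\ne0$.
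The second is an inequality $|b|\le|t|$ or $|t|\le|b|$, with $b\in k_\infty^\times$, that holds on $J$.
The intersection of all these subsets is $\{|\ |_r:r\in J\}$. Their rings of functions are
perfectoid [Sch, Theorem 6.3], hence so is the completion of the direct limit of
these rings for the spectral seminorm. Its spectrum is the intersection, its norm
is the supremum over the spectrum, and $R$ has dense image in it. So it is $B_J$.
\end{proof}

Assume that inertia at $t=0$ acts on $V$ through a pro-$p$ group. By Abhyankar's lemma
the finite extensions cut out by $V$ are then \'etale over $R$. So $V$ defines a local
system on ${\rm Spec}\,R$, and hence on the affinoid perfectoid space attached to $B_J$.
Let $M_J$ be the module of global sections of $V\otimes\widehat\cO$ on its pro-\'etale site. Every
pro-\'etale vector bundle on an affinoid perfectoid space comes from a finite
projective module [KeL, Theorem 3.5.8]. Therefore $M_J$ is projective of rank $d=\dim V$
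over $B_J$, and $M_J=M_{[0,1]}\otimes B_J$.

The group $\Gamma$ acts on $R$, fixing the roots of $t$. Since $V$ is defined over $k(t)$, it
acts continuously and semilinearly on $M_J$. For $r>0$ we have
$M_r=(V\otimes C_r)^{G_{B_r}}$. Let
\[
S(r)\in(A_r\otimes_kk_\infty)[Z]
\]
be the Sen polynomial of $M_r$. By construction $S(0)=S_0(V)$.

\begin{prop}\label{algebraic}
If $r>0$ and $r\notin p^\Q$, then $S(r)\in k_\infty[Z]$.
\end{prop}
\begin{proof}
The completion $F$ of $k(t)$ is the field of series $\sum_{j\in\Z}a_jt^j$ with $|a_j|r^j\to0$.
The field $B=B_r$ consists of the analogous series with exponents in $\Z[1/p]$ and
coefficients in $\widehat k_\infty$. The group $\Z_p(1)\rtimes\Gamma$ acts on $B$ and on $M=M_r$. Here
$\Z_p(1)$ is generated by $\tau:t^{1/p^m}\mapsto\zeta_{p^m}t^{1/p^m}$.

\smallskip
\emph{Step 1: descent to a finite level.} This step is parallel to [Bri]. Let
$\Lambda_0\subset B$ consist of the series with exponents in $p^{-m}\Z$. On any other monomial
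$\tau^{p^m}-1$ is multiplication by a scalar of norm at least $|\zeta_p-1|$. So
Fact~\ref{descent} applies with $C$ independent of $m$. For large $m$ we get a basis $e$ of
$M$ in which $\tau^{p^m}$ has a matrix $U\in GL_d(\Lambda_0)$ close to $1$. For $g\in\Gamma$, its matrix
in the basis $ge$ is $g(U^{1/\eps(g)})$. By Fact~\ref{descent}(b), the $\Lambda_0$-span $M'$ of $e$ is
therefore $\Gamma$-stable. The $\Lambda_0$-linear operator $\theta=\log\tau^{p^m}$ on $M'$ satisfies
$g\theta=\eps(g)\theta g$.

Now $\Lambda_0=F(t^{1/p^m})\widehat\otimes\widehat k_\infty$. For large $n$ choose a basis of $M'$ in which
$\gamma_n$ has a matrix $Q$ over $F(t^{1/p^m})\otimes k_n$ close to $1$, and put $c=\eps(\gamma_n)$. The matrix
of $\theta$ satisfies $Q\gamma_n(\theta)=\theta\cdot cQ$. By Fact~\ref{descent}(b) it has entries in the same
field, so $Q\theta=c\theta Q$ and $\theta$ is nilpotent.

We now write $k,t,\gamma,\tau$ for $k_n,t^{1/p^m},\gamma_n,\tau^{p^m}$, and $F$ for the corresponding field of
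Laurent series. Then $M=D\otimes_FB$, where $D$ is an $F$-vector space on which $\gamma$ acts by
$Q$ and $\tau$ by $\exp\theta$. We have $\gamma\tau\gamma^{-1}=\tau^c$, and $c>1$ is an integer. Keeping the
integral exponents and applying the normalised trace to the coefficients gives an
$F$-linear projection $B\to F$. It induces a projection $\pi:M\to D$ commuting with $\gamma$
and $\tau$.

\smallskip
\emph{Step 2: the thickening.} Put $\mathbb B=B_{dR}^+(C_r)/{\rm Fil}^2$. The kernel of
$\mathbb B\to C_r$ is $C_r\xi$, where $\xi=[(1,\zeta_p,\zeta_{p^2},\dots)]-1$, and Galois acts on $\xi$ through
$\eps$. As $B$ is perfectoid, $H^1(G_B,V\otimes C_r)=0$. So
$\widetilde M=(V\otimes\mathbb B)^{G_B}$ is an extension
\[
0\to M\xi\to\widetilde M\to M\to0 .
\]
Embed $F$ in $\mathbb B$ using the canonical map on $k$ and $t\mapsto[t^\flat]$. The series converge
because, for $|x|\le|p|^j$ with $j\in\Z$, the element $[x^\flat]$ lies in $p^{j-1}$ times the image of
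$A_{\rm inf}$. This follows from $([p^\flat]-p)^2=0$ in $\mathbb B$. The image of $F$ is fixed by $G_B$ and
$\gamma$, while
\[
\tau(f)=f+\xi\,\partial f,\qquad\partial=t\,\frac d{dt}.
\]

Let $\widetilde D$ be the inverse image of $D$ in $\widetilde M$, modulo $(\ker\pi)\xi$. It is an extension of
$F$-vector spaces $0\to D\xi\to\widetilde D\to D\to0$. On it $\gamma$ acts $F$-linearly and $\tau$ acts
unipotently, with $\tau^j(fv)=f\tau^jv+j\,\xi\,\partial f\,\tau^jv$. Both sides are polynomial in $j$, so
$\tilde\theta=\log\tau$ satisfies
\[
\tilde\theta(fv)=f\tilde\theta v+\xi\,\partial f\,v,\qquad\gamma\tilde\theta=c\,\tilde\theta\gamma .
\]
Lifting our basis of $D$, identify $\widetilde D$ with $F^d\xi\oplus F^d$. There are matrices $Y_1,Y_2$ over
$F$ with
\[
\gamma(x,y)=(cQx+Y_1y,\ Qy),\qquad\tilde\theta(x,y)=(\theta x+\partial y+Y_2y,\ \theta y).
\]
Evaluating $\gamma\tilde\theta=c\,\tilde\theta\gamma$ at $(0,y)$ with $y$ constant, we get
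\begin{equation}\label{ode}
c\,\partial Q=c\,(QY_2-Y_2Q)+Y_1\theta-c\,\theta Y_1 .
\end{equation}

\smallskip
\emph{Step 3: the eigenvalues.} Extend $\partial$ to an algebraic closure of $F$, and let $\lambda$ be
an eigenvalue of $Q$. Let $\Pi$ be the projector onto the sum of the generalised
eigenspaces of $Q$ for the eigenvalues in $\lambda c^\Z$. It commutes with $Q$, and with $\theta$
because $Q\theta=c\theta Q$. Multiply (\ref{ode}) by $\Pi Q^{-1}$ and take traces. The commutator
contributes $0$. So do the last two terms together, since $\theta Q^{-1}=cQ^{-1}\theta$. Hence
\[
\tr(\Pi Q^{-1}\partial Q)=0 .
\]
A change of basis alters $\partial Q$ by a commutator with $Q$, and so does not affect this
trace. In a basis where $Q$ is in Jordan form the trace is ${\rm rank}(\Pi)\,\partial\lambda/\lambda$. Thus
$\partial\lambda=0$ for every $\lambda$. The kernel of $\partial$ on $F$ is $k$, so the characteristic polynomial
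of $Q$ has coefficients in $k$. The same then holds for $\log Q/\log c$.
\end{proof}

\begin{prop}\label{interval}
We have $S(r)=S_0(V)$ for all $r\in[0,1]$.
\end{prop}
\begin{proof}
Fix $r_0$, and choose $d$ elements of $M_{[0,1]}$ that form a basis of $M_{r_0}$. By Nakayama's
lemma the quotient by their span is killed by some $g\in B_{[0,1]}$ with $|g|_{r_0}\ne0$. Let $J$
be a closed interval, a neighbourhood of $r_0$ in $[0,1]$, on which $|g|_r\ne0$. By
Lemma~\ref{perfectoid} the module $M_J$ is free. It therefore has a Sen polynomial, which
specialises to $S(r)$ for $r\in J$.

Let $f\in A_J\otimes k_n$ be one of its coefficients. By Proposition~\ref{algebraic}, the image
of $f$ in $A_r\otimes k_n$ lies in $k_n$ for a dense set of $r\in J$. Let $a\in k_n$ be one of these
values. The continuous function $r\mapsto|f-a|_r$ maps a dense subset of $J$ into the closed
countable set $|k_n|\subset\mathbb R$. So it is constant, and as it vanishes somewhere, $f=a$. Thus
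$S(r)$ lies in $k_\infty[Z]$ and is locally constant in $r$.
\end{proof}

\subsection{Application I}

We now prove the Main Theorem. We are free to enlarge $k$.

Suppose first that $X=\PP^1$. We may assume that the two points to be compared are
$t=0$ and $t=\infty$. Replace $t$ by $t^{1/m}$ for a suitable $m$ prime to $p$. This does not change
$S_0(V)$ or $S_\infty(V)$, and inertia at both points now acts through a pro-$p$ group. Apply
Proposition~\ref{interval} to the coordinate $t$ and to the coordinate $1/t$. The field
$B_1$, the module $M_1$ and the action of $\Gamma$ are the same for both. Hence
\[
S_0(V)=S(1)=S_\infty(V).
\]

For general $X$, extend $x\mapsto S_x(V)$ to a homomorphism $S$ from the group of divisors on
$X_{\bar k}$ to the multiplicative group of monic rational functions in $\bar k(Z)$. The latter is
free abelian. Let $f$ be a non-constant function on $X$, and let $V'$ be the induction of
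$V$ from $G_{k(X)}$ to $G_{k(f)}$. By Mackey's formula,
\[
S_y(V')=\prod_{f(x)=y}S_x(V)^{e_x},
\]
where $e_x$ is the ramification index. The case of $\PP^1$ now gives $S({\rm div}\,f)=1$. So $S$
induces a homomorphism from the divisible group ${\rm Pic}^0(X_{\bar k})$ to a free abelian group,
and this must be trivial. Evaluating it at $[x]-[x']$ gives $S_x(V)=S_{x'}(V)$. The Main
Theorem is proved. \qed

\subsection{Application II}

\begin{cor}\label{finite}
Let $\rho$ be as in the Main Theorem. Suppose that at one point of $X$ no two weights of
$\rho$ differ by $1$. Then inertia at every point has finite image, and $\rho$ is ramified at
only finitely many points.
\end{cor}
\begin{proof}
The first assertion follows from the Main Theorem and Lemma~\ref{cusp}. Choose a
stable lattice. The kernel of reduction modulo $2p$ on $GL_n(\Z_p)$ is torsion-free, so $\rho$
is unramified wherever $\rho$ mod $2p$ is.
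\end{proof}

\begin{cor}\label{isolated}
Let $k$ be a number field, and let $\rho:G_{k(t)}\to GL_n(\Z_p)$ be continuous with torsion-free
image. Suppose that $\rho$ is unramified at $a\in\PP^1(k)$, and that its specialisation at $a$ is
unramified at one prime above $p$. Then $\rho$ factors through $G_k$.
\end{cor}
\begin{proof}
Over the completion of $k$ at that prime, all weights at $a$ are $0$. By
Corollary~\ref{finite}, inertia at every point of $\PP^1$ has finite, hence trivial, image.
Now use that $\PP^1_{\bar k}$ is simply connected.
\end{proof}

\noindent
Remark: In [KLR, \S2.3] a Galois extension of a number field is constructed which is
unramified above $7$ and whose group is the first congruence subgroup of $SL_2(\Z_7)$.
This group is torsion-free, so Corollary~\ref{isolated} applies.

\subsection{Application III}

From now on $k$ is a number field. Let $\bG$ be a split connected reductive group over
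$\Z$, with split maximal torus $\bT$, normaliser $\bN$ and Weyl group $W$. Let $\F$ be a finite
field of characteristic $p$. A \emph{lift} of a homomorphism to $\bG(\F)$ is a continuous
homomorphism to $\bG(\cO)$ that reduces to it. Here $\cO$ is the ring of integers of any
finite extension $E$ of $\Q_p$ whose residue field contains $\F$. If $\bG$ is a torus, the
Teichm\"uller lift always exists.

\begin{theorem}\label{nolift}
Let $p$ be any prime, and suppose that $\bG$ is not a torus. There are a cyclotomic field
$k$, a curve $X$ over $k$, a finite field $\F$ of characteristic $p$ and a continuous surjection
\[
\rhob:G_{k(X)}\to\bG(\F)
\]
that has no lift. If $\bG=GL_2$ and $p\ge5$, one can take $k=\Q$ and $\F=\F_p$.
\end{theorem}

We prepare for the proof. Call a subgroup of $\bT(\F)$ \emph{regular} if no root is trivial
on it.

\begin{lemma}\label{normaliser}
Let $\rho:D\to\bG(\cO)$ be a continuous homomorphism from a profinite group. Suppose $D$ has
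a closed normal subgroup $P$ of order prime to $p$ whose residual image is a regular
subgroup of $\bT(\F)$. Then $\rho(D)\subset\bN(\cO)$, after conjugation by an element that reduces
to $1$.
\end{lemma}
\begin{proof}
By Schur--Zassenhaus we may assume that $\rho|_P$ is the Teichm\"uller lift. The connected
centraliser of $\rho(P)$ in $\bG_E$ is then $\bT_E$, and $\rho(D)$ normalises it.
\end{proof}

Let $k$ be abelian over $\Q$, and let $\ell\ne p$ be a prime that splits completely in $k$. For
$\lambda\mid\ell$ and $0<r\le1$, let $H_{\lambda,r}$ be the completion of $k_\lambda(t)=\Q_\ell(t)$ for the Gauss norm
with $|t|=r$. Put $H_{\lambda,0}=k_\lambda((t))$. Let $\mathcal R$ be the $\ell t$-adic completion of $\cO_k[t]$. It
consists of the power series over $\cO_k$ whose coefficients tend to $0$ $\ell$-adically. Its
fraction field $L$ embeds in $k((t))$ and in every $H_{\lambda,r}$.

\begin{definition}
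A homomorphism $\beta:G_{k(t)}\to\bG(\F)$ is \emph{cuspidal} if for every lift $\rho$ of
$\beta|_{G_{k((t))}}$ the image of inertia under $\Ad\rho$ is infinite. A homomorphism
$\beta:G_{k(t)}\to\bN(\F)$ is \emph{rigid} if:
\begin{itemize}
\item[\rm(i)] $\beta(G_{k((t))})\subset\bT(\F)$, and the image of inertia at $t=0$ is regular;
\item[\rm(ii)] for all $\lambda\mid\ell$ and $0<r\le1$, the image of the wild inertia group of $H_{\lambda,r}$
is a regular subgroup of $\bT(\F)$;
\item[\rm(iii)] for all $\lambda\mid\ell$, the image of $G_{H_{\lambda,1}}$ in $W$ fixes no nonzero element of
the root lattice.
\end{itemize}
\end{definition}

\begin{prop}\label{rigid}
If $\beta$ is rigid and $\rho$ is a lift of $\beta|_{G_L}$, then $\Ad\rho(G_{k((t))})$ is finite.
\end{prop}
\begin{proof}
Fix $\lambda$, and write $D_r=G_{H_{\lambda,r}}$ for $0\le r\le1$. The action on $\overline\F_\ell$ gives a
surjection $\deg:D_r\to\widehat\Z$. By (i), (ii) and Lemma~\ref{normaliser} we can conjugate
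$\rho|_{D_r}$ into $\bN(\cO)$. The kernel $D_r'$ of $D_r\to W$ then maps to $\bT(\cO)$. Let $e$ be the number
of roots of unity in $E$, so that $(\cO^\times)^e$ is a torsion-free pro-$p$ group.

We claim that any character $\chi:D_r'\to(\cO^\times)^e$ factors through $\deg$. It kills wild
inertia, which is pro-$\ell$. It kills tame inertia, and for $r=0$ also inertia at $t=0$,
because conjugation acts on their pro-$p$ parts through a character of infinite order.
So $\chi$ is a character of the Galois group of the residue field, which is finite or a
global function field. In the second case class field theory shows that $\chi$ is
everywhere unramified and trivial on the finite group ${\rm Pic}^0$. This proves the claim.

Put $n=e|W|$. By the claim, for $\sigma\in D_r$ the element $\rho(\sigma^n)\in\bT(\cO)$ depends only on
$a=\deg\sigma$. Let $P_r(a)\in\cO[Z]$ be the characteristic polynomial of $\Ad\rho(\sigma^n)$. It is
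continuous in $a$.

Take $r=1$. Conjugation preserves degrees, so $\rho(\sigma^n)$ is fixed by the image of $D_1$ in $W$.
By (iii), every root takes a value of finite order on it. These values are $e$-th
powers, so they equal $1$. Thus $P_1(1)$ is a power of $Z-1$.

Next we show that $r\mapsto P_r(1)$ is continuous. Fix $r_0$ and $m$. Choose $N$ such that
$P_{r_0}(a)\equiv P_{r_0}(1)$ mod $p^m$ whenever $a\equiv1$ mod $N$. The pair ($\rho$ mod $p^m$, $\deg$ mod $N$)
cuts out a finite Galois extension of the fraction field of $\Q_\ell\langle t\rangle$, with group $\Delta$
say. Let $Y$ be the Berkovich spectrum [Be] of the integral closure of $\Q_\ell\langle t\rangle$ in this
extension. It is a compact Hausdorff space, and $Y/\Delta$ is the closed unit disc. The
image of $D_r$ in $\Delta$ is the stabiliser of a point of $Y$ above $|\ |_r$. All points near a
given $y\in Y$ have stabiliser contained in that of $y$. Moreover $Y\to Y/\Delta$ is open, and
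$r\mapsto|\ |_r$ is continuous on $[0,1]$. So for $r$ near $r_0$ the image of $D_r$ is conjugate to a
subgroup of the image of $D_{r_0}$. It follows that $P_r(1)\equiv P_{r_0}(1)$ mod $p^m$.

As $\cO$ is totally disconnected, $P_r(1)$ is constant. So $P_0(1)$ is a power of $Z-1$, for
every $\lambda$.

Finally, by (i) and Lemma~\ref{normaliser} we may assume $\rho(G_{k((t))})\subset\bT(\cO)$. Let $\alpha$ be a
root and put $\chi=(\alpha\circ\rho)^e$. As above, $\chi$ kills inertia at $t=0$, and is a character of $G_k$
unramified outside $p$. We have just shown that it kills Frobenius at every $\lambda\mid\ell$. Choose
$\pi\equiv1$ mod $p^2$ generating a power of one such $\lambda$. By class field theory, $\chi$ viewed on
$(\cO_k\otimes\Z_p)^\times$ kills all conjugates of $\pi$. These conjugates are multiplicatively
independent, because $\ell$ splits completely. Up to sign,
\[
\det(\log_p\sigma\sigma'\pi)_{\sigma,\sigma'\in\Gal(k/\Q)}=\prod_\varphi\ \sum_\sigma\varphi(\sigma)\log_p\sigma\pi ,
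\]
where $\varphi$ runs over the characters of $\Gal(k/\Q)$. By Brumer's theorem [Bru], $p$-adic
logarithms of algebraic numbers that are independent over $\Q$ are independent over
$\overline\Q$. So the determinant is nonzero, and the conjugates of $\pi$ topologically generate
an open subgroup of $(\cO_k\otimes\Z_p)^\times$. Hence $\chi$ has finite order. This holds for all $\alpha$,
and the proposition follows.
\end{proof}

\begin{lemma}\label{exist}
Suppose $\bG$ is not a torus. For a suitable cyclotomic field $k$ and suitable $\ell$ and $\F$,
there exist a cuspidal homomorphism $\beta_0$ and a rigid homomorphism $\beta_1$. If $\bG=GL_2$ and
$p\ge5$, one can take $k=\Q$, $\ell=2$ and $\F=\F_p$.
\end{lemma}
\begin{proof}
We will detect wild ramification as follows. Let $k_0$ be $\Q_\ell$ or $\Q_\ell(\mu_\ell)$, with uniformiser
$\varpi$, and let $H$ be the completion of $k_0(t)$ for a Gauss norm with $0<r\le1$.
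\begin{itemize}
\item[$(*)$] In an unramified extension of $H$, neither $t$ nor $\varpi$ is of the form $\delta^\ell v$ with
$v$ a unit whose residue lies in $\overline\F_\ell$. If $r=1$, then $\varpi$ is not of this form for any
unit $v$.
\end{itemize}
If $r\notin\ell^\Q$ this is clear from the value group. Otherwise write $r=|\varpi|^{a/b}$ in lowest
terms. Then $t$ and $\varpi$ have normalised valuations $a$ and $b$, and the residue field is
generated over $\F_\ell$ by the class $s$ of $t^b/\varpi^a$. If $t=\delta^\ell v$ then $\ell\mid a$, and if $\varpi=\delta^\ell v$
then $\ell\mid b$. In either case $s$ would be an $\ell$-th power in a separable extension of $\F_\ell(s)$,
which is false. For $r=1$ we have $b=1$. This proves $(*)$.

\smallskip
\emph{The case of $GL_2(\F_p)$.} Let $\beta_0=\left(\begin{smallmatrix}\bar\eps&\kappa\\0&1\end{smallmatrix}\right)$, with $\kappa$ the Kummer
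cocycle of $t$. Let $\rho$ be a local lift, and let $\tau$ generate the pro-$p$ part of inertia at
$t=0$. Then $\rho(\tau)$ is conjugate to $\rho(\tau)^a$ for all $a$ prime to $p$. Its eigenvalues are
therefore $p$-power roots of unity with at most two conjugates over $\Q$. As $p\ge5$ they
equal $1$. So $\rho(\tau)$ is a nontrivial unipotent, and $\beta_0$ is cuspidal.

Let $\pm x,\pm y$ be the roots of $Z^4-Z^2+t$, and let $\beta_1$ be the action on them by signed
permutation matrices. We may take $x\in\Q((t))$, and $(xy)^2=t$; this gives (i). Over $H_{2,r}$
the polynomial $Z^2-Z+t$ has separable reduction. So inertia fixes $x^2$ and $y^2$, and acts
diagonally through a $2$-group. By $(*)$ it does not fix $xy$; this gives (ii). Condition
(iii) holds because $Z^2-Z+t$ is irreducible over $\F_2(t)$.

\smallskip
\emph{The general case.} Let $\dot w\in\bN(\overline\F_p)$ lift a Coxeter element $w$, and let $n$ be the
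order of $\dot w$. Fix a root $\alpha_0$. Choose a cocharacter $\nu$ of $\bT$ orthogonal to no root, and a
cocharacter $\nu'$ orthogonal to the roots $\pm\alpha_0$ only. Let $m\ne p$ be a prime exceeding
every $|\langle\alpha,\nu\rangle|$, and so large that in characteristic $0$ the element $\nu'(\zeta_m)$ has the same
centraliser $\mathbf M$ as $\nu'$. The adjoint group of $\mathbf M$ is $PGL_2$. Put $k=\Q(\mu_{pmn})$, and take a
prime $\ell\equiv1$ mod $pmn$. Take $\F$ containing $\mu_{m\ell}$, with $\dot w\in\bN(\F)$ and $[\F:\F_p]\ge3$.

We construct $\beta_0$. Fix $\lambda\mid\ell$. Choose $b,b'\in k$ with $b$ a uniformiser at $\lambda$ and $b'$ a unit
that is not a $p$-th power mod $\lambda$. Let $\kappa_t,\kappa_b,\kappa_{b'}$ be the Kummer characters with values
in $\F_p$, and let $\kappa'_t$ be the Kummer character of $t$ with values in $\mu_m(\F)$. Choose
$a_1,a_2,a_3\in\F$ independent over $\F_p$, and put
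\[
\beta_0=\nu'(\kappa_t')\cdot u_{\alpha_0}(a_1\kappa_t+a_2\kappa_b+a_3\kappa_{b'}),
\]
where $u_{\alpha_0}$ parametrises the root group. Let $\rho$ be a lift on $G_{k((t))}$. The image of
the pro-$m$ part of inertia is central in the image of $\rho$, as $\mu_m\subset k$. After conjugation it
is generated by $\nu'(\zeta_m)$. So $\rho$ takes values in $\mathbf M$, and we let $\rho'$ be its projection to
$PGL_2$.

A Sylow pro-$p$ subgroup $P$ of $G_{k_\lambda((t))}$ has a normal subgroup $\Z_p(1)^2$, generated by
inertia elements $\tau$ at $t=0$ and $\tau'$ at $\lambda$. The reduction of $\rho'(P)$ is $(\Z/p)^3$, and $\tau,\tau'$
generate a subgroup $(\Z/p)^2$ of it. Each of $\rho'(\tau),\rho'(\tau')$ is quasi-unipotent, so is
unipotent or of finite order. Suppose $\rho'(\tau)$ has finite order. Then so does $\rho'(\tau')$, which
commutes with it. They generate a non-cyclic finite abelian subgroup of $PGL_2(E)$,
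which must be a Klein four-group. Hence $p=2$, and $\rho'(P)$ is a $2$-subgroup of its
normaliser $S_4$. Such a group has two generators and cannot map onto $(\Z/2)^3$. So
$\rho'(\tau)$ has infinite order, and $\beta_0$ is cuspidal.

We construct $\beta_1$. Let $u^n=1+t$ and $f(u)=1+u+\dots+u^{n-1}$. With $aa'\equiv1$ mod $\ell$ and
$\varpi=1-\zeta_\ell$, put
\[
y(u)=\prod_{a=1}^{\ell-1}\big(1+(1-\zeta_\ell^a)f(u)\big)^{a'}\equiv1-\varpi f(u)\pmod{\varpi^2}.
\]
The automorphism $\zeta_\ell\mapsto\zeta_\ell^a$ raises $y$ to the power $a$ modulo $\ell$-th powers. So the Kummer
character of $y$ descends to a character $\chi_\ell:G_{k(u)}\to\mu_\ell(\F)$. Let $\chi_m:G_{k(u)}\to\mu_m(\F)$ be the
Kummer character of $u-1$. Inducing $\chi_m\chi_\ell$ gives a homomorphism from $G_{k(t)}$ to the
wreath product $\mu_{m\ell}\wr\Z/n$. Let $\beta_1$ be its composite with
\[
\mu_{m\ell}\wr\Z/n\to\bN(\F),\qquad((x_j)_j,i)\mapsto\Big(\prod_j\dot w^j\nu(x_j)\dot w^{-j}\Big)\dot w^i .
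\]
On $G_{k(u)}$ the $j$-th component is $\chi_m\chi_\ell$ with $u$ replaced by $\zeta^ju$, where $\zeta$ is a primitive
$n$-th root of unity.

Embed $k(u)$ in $k((t))$ with $u\equiv1$ mod $t$. The image of inertia is $\nu(\mu_m)$, so (i) holds.
The polynomial $Z^n-1-t$ is irreducible over $\F_\ell(t)$, and $w$ fixes no nonzero element of
the root lattice, so (iii) holds.

For (ii), note that $u$ generates an unramified extension of $H_{\lambda,r}$, so inertia maps to
$\bT(\F)$. When $r<1$ we may take $|u-1|<1$. Let $\alpha$ be a root, and put $c_j=\langle\alpha,w^j\nu\rangle$. On wild
inertia, $\alpha\circ\beta_1$ is the Kummer character of
\[
\prod_jy(\zeta^ju)^{c_j}\equiv1-\varpi g(u)\pmod{\varpi^2},\qquad g(u)=\sum_jc_jf(\zeta^ju).
\]
Now $g(1)=nc_0$ is prime to $\ell$. So $g(u)$ is a unit, with constant residue if $r<1$. Suppose
the product equals $(1+\delta)^\ell$ in an unramified extension of $H_{\lambda,r}(\mu_\ell)$. Then
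$|\delta^\ell+\varpi g(u)|<|\varpi|$, contrary to $(*)$. Thus $\alpha\circ\beta_1$ is nontrivial on wild inertia, and $\beta_1$
is rigid.
\end{proof}

It remains to put $\beta_0$ and $\beta_1$ on one curve.

\begin{lemma}\label{glue}
Let $\Delta$ be a finite group, and let $\beta_0,\beta_1:G_{k(t)}\to\Delta$ be continuous homomorphisms. There
are a curve $X$ over $k$ with $k(X)\supset k(t)$, a surjection $\rhob:G_{k(X)}\to\Delta$, and two
$k(t)$-embeddings $\iota_0,\iota_1:k(X)\to L$, such that the pullback of $\rhob$ along $\iota_i$ is conjugate
to $\beta_i|_{G_L}$.
\end{lemma}
\begin{proof}
Let $Y$ be the locus where $\Delta$ acts freely in its regular representation over $k$. Put
$U=Y/\Delta$ and $d=\dim U$. Let $Y_i\to U_{k(t)}$ be the twist of $Y$ by $\beta_i$. Over $Y_i$ the torsor
$Y\to U$ becomes the constant torsor given by $\beta_i$. By Hilbert's Theorem 90, $Y_i$ is open in
an affine space. Choose points $y_i\in Y_i(k(t))$ with distinct images in $U$. Choose an
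\'etale map $z:U'\to\mathbb A^d$ on an open set $U'\subset U_{k(t)}$ containing both images, and sending
both to $0$.

Near $y_i$, the \'etale $\mathbb A^d$-scheme $Y_i|_{U'}$ is given by a system $\Phi_i(z,v)=0$, with as many
equations as variables $v$. We may take the coefficients in $\cO_k[t]$ and the point $y_i$ at
the origin. The Jacobian determinant $\delta_i\in\cO_k[t]$ at the origin is nonzero. Put
$\delta=\ell t(\delta_0\delta_1)^2$. By Hensel's lemma in $\mathcal R$ [Bo], both systems have solutions in $\mathcal R$
whenever $z\in\delta\mathcal R^d$.

Take $z_j=\delta\cdot(a_j+b_jt)$ with $a_j,b_j\in\Z$. The rational map $(t,z/\delta)$ from $\mathbb A^1\times Y$ to
$\mathbb A^{d+1}$ is dominant. By Bertini's theorem [J, Th\'eor\`eme 6.3], the inverse image of a
general line is geometrically irreducible. So for general $a_j,b_j$ the fibre of $U'$ over
$z$ is ${\rm Spec}\,k(X)$ for a curve $X$, and the torsor $Y$ is connected over it. This defines
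$\rhob$. The solutions above are $L$-points of $Y_i$ lying over this fibre, and they give $\iota_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nolift}]
Apply Lemma~\ref{glue} with $\Delta=\bG(\F)$ to the homomorphisms of Lemma~\ref{exist}. Since
$L\subset k((t))$, the embedding $\iota_i$ defines a point $x_i\in X(k)$ at which the completion of $k(X)$
is $k((t))$. Suppose $\rho$ is a lift of $\rhob$. Choose a prime $v\mid p$ of $k$, and let $V$ be $\Ad\rho$,
regarded as a $\Q_p$-representation of $G_{k_v(X)}$. As $\beta_0$ is cuspidal, Lemma~\ref{cusp} shows
that two weights of $V$ at $x_0$ differ by $1$. By Proposition~\ref{rigid}, all weights of $V$ at
$x_1$ are $0$. This contradicts the Main Theorem.
\end{proof}

\subsection{Some remarks}

For $\bG=GL_2$, the representation of Theorem~\ref{nolift} passes the obvious tests. It lifts
modulo $p^2$, it lifts over an extension of degree prime to $p$ [DF], and each of its
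specialisations to a number field lifts [Lu]. Our argument does not locate a finite
level at which lifting fails. It uses that a Laurent series with derivative $0$ is
constant, and this is false modulo $p^n$.

\begin{quest}
Does every two-dimensional mod $p$ representation of the absolute Galois group of a
field lift modulo $p^3$?
\end{quest}

The construction of the next section is analytic, and we have not been able to
decide whether it has a global counterpart.

\begin{quest}
Let $X$ be a curve over a number field $k$. Can a continuous $p$-adic representation of
$G_{k(X)}$ that is irreducible on $G_{\bar k(X)}$ be ramified at infinitely many points of $X$?
\end{quest}

Nothing here settles the expectation in [KLR] that finitely ramified pure rational
representations of number fields are motivic.

\section{Infinite ramification over $p$-adic curves}

We show that the hypothesis of Corollary~\ref{finite} cannot be dropped, even for
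geometrically irreducible representations. The method is the patching of rigid
analytic covers, as in [H]. We multiply the Tate parameter of an elliptic surface by
an infinite product.

\begin{theorem}
For every prime $p$ there is a continuous representation $\rho:G_{\Q_p(t)}\to GL_2(\Z_p)$, with
weights $0$ and $1$, that is absolutely irreducible on $G_{\overline\Q_p(t)}$ and ramified at
infinitely many points.
\end{theorem}
\begin{proof}
Over the $j$-line consider the elliptic curve
\[
\mathcal E:\quad y^2+xy=x^3-\frac{36x+1}{j-1728}.
\]
It has $c_4=-c_6=j/(j-1728)$ and discriminant $j^2/(j-1728)^3$. Its local monodromy has order
$6$ at $j=0$ and order $4$ at $j=1728$. For $|j|>1$ it is isomorphic to the Tate curve with
parameter $q=j^{-1}+\cdots$. Indeed the two differ by the quadratic twist by $E_6/E_4$, which
lies in $1+24q\Z[[q]]$ and so is a square.

Let $Y$ be the disc $|pj|\le1$, and let $C\subset Y$ be the circle $|pj|=1$, on which $q/p$ is a
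coordinate. Let $Y'$ be a second closed unit disc, with coordinate $z$. Glue the circle
$|z|=1$ to $C$ by
\[
q=pz\prod_{i\ge1}(1-p^i/z)^{p^i}.
\]
Since $q/p\equiv z$ mod $p$, this is an isomorphism of formal tori. The glued formal scheme
is smooth and proper over $\Z_p$ with special fibre $\PP^1$. So its generic fibre is $\PP^1_{\Q_p}$.

For an invertible function $a$, let $K_n(a)$ be the finite \'etale group of pairs $(i,x)$ with
$i\in\Z$ and $x^{p^n}=a^i$, modulo the subgroup generated by $(p^n,a)$. There are maps
$K_{n+1}(a)\to K_n(a)$ given by $(i,x)\mapsto(i,x^p)$. An identity $a=a'g^{p^n}$ gives an isomorphism
$K_n(a)\to K_n(a')$, namely $(i,x)\mapsto(i,xg^{-i})$. On $C$ we have $\mathcal E[p^n]=K_n(q)$. Put
\[
q_n=pz\prod_{1\le i<n}(1-p^i/z)^{p^i},\qquad g_n=\prod_{i\ge n}(1-p^i/z)^{p^{i-n}} .
\]
Then $q_n$ is a rational function of $z$, and $q=q_ng_n^{p^n}$ on $C$. So $\mathcal E[p^n]$ on $Y$ and $K_n(q_n)$
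on $Y'$ glue to a finite \'etale group over the complement of finitely many points. The
identities $q_{n+1}=q_n(1-p^n/z)^{p^n}$ and $g_n=(1-p^n/z)\,g_{n+1}^p$ make these groups into an inverse
system.

Both pieces are restrictions of algebraic covers, so each group extends by
normalisation to a finite cover of $\PP^1$. By rigid GAGA these covers are algebraic, as
are their group laws and transition maps. The inverse limit is a representation
$\rho:G_{\Q_p(t)}\to GL_2(\Z_p)$.

Inertia at $z=p^i$ acts by $\left(\begin{smallmatrix}1&p^i\\0&1\end{smallmatrix}\right)$, so there are infinitely many branch points.
Inertia is unipotent at every point other than $j=0$ and $j=1728$. If $\rho$ were reducible
on $G_{\overline\Q_p(t)}$ after an extension of scalars, it would yield a character ramified at these
two points only, with inertia of order $6$ at one and $4$ at the other. This is
impossible, since the two inertia groups have the same image in the fundamental group
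of the twice punctured line. Finally, at a general point of $Y$ the fibre of $\rho$ is the
Tate module of an elliptic curve, so the weights are $0$ and $1$.
\end{proof}

\section*{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[BC] Berger, L., Colmez, P., {\it Familles de repr\'esentations de de Rham et monodromie
$p$-adique}, Ast\'erisque 319 (2008), 303--337.

[Be] Berkovich, V., {\it Spectral theory and analytic geometry over non-Archimedean
fields}, Amer. Math. Soc., 1990.

[Bo] Bourbaki, N., {\it Alg\`ebre commutative}, Chapitre III, \S4.

[Bri] Brinon, O., {\it Une g\'en\'eralisation de la th\'eorie de Sen}, Math. Ann. 327 (2003),
793--813.

[Bru] Brumer, A., {\it On the units of algebraic number fields}, Mathematika 14 (1967),
121--124.

[DC] De Clercq, C., {\it Three commuting matrices whose lifts never commute},
arXiv:2611.30952.

[DF] De Clercq, C., Florence, M., {\it Lifting low-dimensional local systems},
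arXiv:1812.08068.

[H] Harbater, D., {\it Galois coverings of the arithmetic line}, Lecture Notes in Math.
1240, Springer, 1987, 165--195.

[J] Jouanolou, J.-P., {\it Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

[KeL] Kedlaya, K., Liu, R., {\it Relative $p$-adic Hodge theory, II: Imperfect period
rings}, arXiv:1602.06899.

[Kh] Khare, C., {\it Base change, lifting, and Serre's conjecture}, J. Number Theory 63
(1997), 387--395.

[KhL] Khare, C., Larsen, M., {\it Liftable groups, negligible cohomology and Heisenberg
representations}, arXiv:2009.01301.

[KLR] Khare, C., Larsen, M., Ramakrishna, R., {\it Constructing semisimple $p$-adic Galois
representations with prescribed properties}, Amer. J. Math. 127 (2005), 709--734.

[LZ] Liu, R., Zhu, X., {\it Rigidity and a Riemann--Hilbert correspondence for $p$-adic
local systems}, Invent. Math. 207 (2017), 291--343.

[Lu] Luo, Y., {\it Lifting mod $p$ Galois representations over global fields},
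arXiv:2612.44356.

[MS] Merkurjev, A., Scavia, F., {\it The lifting problem for Galois representations},
arXiv:2501.18906.

[P] Petrov, A., {\it Geometrically irreducible $p$-adic local systems are de Rham up to a
twist}, Duke Math. J. 172 (2023), 963--994.

[R] Ramakrishna, R., {\it Infinitely ramified Galois representations}, Ann. of Math. 151
(2000), 793--815.

[Sc] Scavia, F., {\it The lifting problem for Galois representations of global fields},
arXiv:2611.17255.

[Sch] Scholze, P., {\it Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245--313.

[Se] Sen, S., {\it Continuous cohomology and $p$-adic Galois representations}, Invent.
Math. 62 (1980), 89--116.

[Sh] Shimizu, K., {\it Constancy of generalized Hodge--Tate weights of a local system},
Compos. Math. 154 (2018), 2606--2642.

[T] Tate, J., {\it $p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966),
Springer, 1967, 158--183.

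\end{document}
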